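\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\nat}{\natural}
\newcommand{\simKK}{\sim_{KK}}
\newcommand{\rel}{\mathrel{R}}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\id}{id}

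\title[The complexity of $KK$-equivalence]{The Borel Complexity of $KK$-Equivalence and of the Universal Coefficient Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $KK$-equivalence of separable $C^*$-algebras is a complete analytic equivalence relation, and that the algebras satisfying the UCT form a complete analytic set. Both phenomena occur among unital simple purely infinite algebras, and both disappear under nuclearity. For nuclear algebras the UCT is a Borel condition, and $KK$-equivalence has exactly the complexity of graph isomorphism. Kirchberg algebras are classifiable by countable structures whether or not they satisfy the UCT. These results answer questions of Pi, Szachniewicz and Tartarotti.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kasparov's $KK$-theory makes the separable $C^*$-algebras into an additive category. Isomorphism in this category is called \emph{$KK$-equivalence} and written $\simKK$. Two theorems explain its role in the classification program. Rosenberg and Schochet \cite{RS} showed that algebras satisfying their universal coefficient theorem (UCT) are determined up to $KK$-equivalence by $K$-theory. Kirchberg and Phillips \cite{Kir,Phi} showed that $KK$-equivalence determines \emph{Kirchberg algebras}, that is, separable nuclear simple purely infinite $C^*$-algebras, in the following sense.

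\begin{theorem}[Kirchberg--Phillips]\label{thm:KP}
Two unital Kirchberg algebras are isomorphic if and only if there is a $KK$-equivalence between them which preserves the class of the unit in $K_0$.
\end{theorem}

Skandalis \cite{Ska88} found algebras which fail the UCT. Whether a nuclear algebra can fail it is the UCT problem. It is therefore natural to ask how complicated $KK$-equivalence is in general, and whether anything can replace $K$-theory as a complete invariant.

Borel reducibility makes these questions precise (see Section \ref{sec:prelim}). Isomorphism of separable $C^*$-algebras is known to be exactly as complicated as the most complicated orbit equivalence relation of a Polish group action \cite{EFPRTT,Sab}. For $KK$-equivalence, a lower bound comes from abelian groups. Gardella and Lupini \cite{GL} realized countable abelian groups, in a Borel way, as the $K$-theory of Kirchberg algebras satisfying the UCT. It follows that $\simKK$ is not Borel and, by the theorem of Paolini and Shelah \cite{PS}, that graph isomorphism reduces to it. An upper bound was obtained by Pi, Szachniewicz and Tartarotti, as a step towards their game-theoretic form of the classification theorem.

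\begin{theorem}[{\cite[\S 3.4]{PST}}]\label{thm:PST}
$KK$-equivalence of separable $C^*$-algebras is analytic. So is the set of unital separable $C^*$-algebras satisfying the UCT.
\end{theorem}

They ask for the Borel cardinality of $KK$-equivalence, and whether the UCT class is strictly analytic \cite[\S 3.5]{PST}; see also \cite[Problem 9.3]{FTT14}. We answer both questions. Our main result is that $KK$-equivalence is as complicated as an analytic equivalence relation can be.

\begin{main}\label{main:KK}
$KK$-equivalence of separable $C^*$-algebras is a complete analytic equivalence relation. More precisely, let $R$ be any analytic equivalence relation on a standard Borel space. There is a Borel assignment $x\mapsto D_x$ of separable unital simple purely infinite $C^*$-algebras such that
\[ x\rel y \iff D_x\simKK D_y. \]
The algebras $D_x$ can be chosen to be all equivalent in $E$-theory.
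\end{main}

\begin{main}\label{main:UCT}
The set of unital separable $C^*$-algebras satisfying the UCT is complete analytic, and in particular it is not Borel. This is witnessed by simple purely infinite algebras with trivial $K$-theory.
\end{main}

Isomorphism classes of separable metric structures are Borel, and so are the model classes of $L_{\omega_1,\omega}$-sentences \cite{BDNT}. Hence no Borel assignment of groups, Banach spaces up to isometry, $C^*$-algebras, or any other separable metric structures is a complete invariant for $KK$-equivalence. In particular, \emph{$KK$-equivalence is strictly more complicated than isomorphism of separable $C^*$-algebras}. Likewise, no $L_{\omega_1,\omega}$-sentence axiomatizes the UCT. Theorem \ref{main:KK} puts $KK$-equivalence at the level of linear isomorphism of separable Banach spaces \cite{FLR}.

It is observed in \cite[\S 3.5]{PST} that a nuclear version of Theorem \ref{main:UCT} would solve the UCT problem in the negative. We show that there is no such version, and we determine the complexity of the nuclear case.

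\begin{main}\label{main:nuclear}
The set of separable nuclear $C^*$-algebras satisfying the UCT is Borel. Each of the following relations is Borel bireducible with isomorphism of countable graphs:
\begin{enumerate}
\item $E$-equivalence of separable $C^*$-algebras;
\item $KK$-equivalence of separable nuclear $C^*$-algebras;
\item isomorphism of unital Kirchberg algebras, without assuming the UCT.
\end{enumerate}
\end{main}

We do not decide the UCT problem. Theorem \ref{main:nuclear} says that, whatever its answer, Kirchberg algebras have a complete invariant which is an explicit countable structure.

\subsection{Methods}
The proofs of Theorems \ref{main:KK} and \ref{main:UCT} pass through \emph{tagged spaces}: pointed zero-dimensional compact spaces with a sequence of distinguished closed subsets. We compare them in two ways. A \emph{morphism} is a continuous map respecting this structure, and a \emph{simulation} is a multivalued, lower semicontinuous version of a morphism. The descriptive set theoretic input is the following. It is deduced from the normal form of Louveau and Rosendal \cite{LR}.

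\begin{main}\label{main:coding}
Let $R$ be an analytic quasi-order on $2^\omega$. There are tagged spaces $X_x$, for $x\in 2^\omega$, such that the following are equivalent:
\begin{enumerate}
\item $x\rel y$;
\item there is a morphism $X_y\to X_x$;
\item there is a simulation of $X_y$ in $X_x$.
\end{enumerate}
\end{main}

The operator algebraic input places $KK$-equivalence between the two comparisons.

\begin{main}\label{main:sandwich}
To every tagged space $X$ one can associate a separable $C^*$-algebra $A_X$ with the following properties.
\begin{enumerate}
\item If there are morphisms $Y\to X$ and $X\to Y$, then $A_X\simKK A_Y$.
\item If $A_X\simKK A_Y$, then there is a simulation of $Y$ in $X$.
\end{enumerate}
\end{main}

The two morphisms in (1) need not be related in any way. This is what allows $KK$-equivalence to behave like bi-embeddability. The argument runs as follows.
\begin{enumerate}
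\item[(i)] We label the closed subsets of $X$ by finite-dimensional representations of the free group $\F$ on two generators. This gives an algebra $B_X$ with a surjection onto $C^*_r(\F)$, and $A_X$ is the mapping cone of the inclusion of its kernel. A pullback argument proves (1).
\item[(ii)] A spectral gap produces a projection in a tensor product built from $B_X$, and this projection gives a nonzero element of a $KK$-invariant of $A_X$.
\item[(iii)] A $KK$-class which does not kill this element yields a completely positive map $B_X\to B_Y$ which does not kill the projection at the base point. Such a map has to respect the labels, so its support is a simulation.
\end{enumerate}

Several ideas here have a history. The use of Kazhdan-type projections in tensor products to obstruct $KK$-equivalence and excision is due to Skandalis \cite{Ska88,Ska91}. Spectral gaps of finite-dimensional representations were used by Wassermann \cite{Was} to obstruct completely positive liftings, and by Junge and Pisier \cite{JP} to separate operator spaces. When $X$ is a point, $B_X$ is essentially the extension of Haagerup and Thorbj{\o}rnsen \cite{HT}. Theorem \ref{main:nuclear} is proved separately, by coding Blackadar's shape theory \cite{Bla85} in a countable structure and applying Dadarlat's comparison of shape theory with $E$-theory \cite{Dad}.

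\section{Descriptive set theory and tagged spaces}

\subsection{Preliminaries on Borel reducibility}\label{sec:prelim}
Our reference is \cite{Kec}. A subset of a standard Borel space is \emph{analytic} if it is a Borel image of a standard Borel space. Suslin's theorem says that a set is Borel exactly when both it and its complement are analytic. An analytic set is \emph{complete} if every analytic subset of $2^\omega$ is its preimage under a Borel map. Such a set is not Borel.

An equivalence relation $R$ is \emph{Borel reducible} to $R'$ if there is a Borel map $f$ with $x\rel y\iff f(x)\mathrel{R'}f(y)$. An analytic equivalence relation is \emph{complete} if every analytic equivalence relation reduces to it. It suffices to test this on relations on $2^\omega$. Isomorphism of countable structures, in any countable language, is Borel reducible to isomorphism of countable graphs.

We write $x|k$ for the first $k$ terms of a sequence $x$. Arithmetic operations on sequences are performed termwise. A \emph{quasi-order} is a reflexive transitive relation.

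\begin{fact}[{\cite[Theorem 2.4]{LR}}]\label{fact:LR}
For every analytic quasi-order $R$ on $2^\omega$ there is a tree $T\subseteq\bigcup_k 2^k\times2^k\times\omega^k$ such that:
\begin{enumerate}
\item[(a)] $x\rel y$ if and only if there is $\alpha\in\omega^\omega$ with $(x|k,y|k,\alpha|k)\in T$ for all $k$;
\item[(b)] $(u,u,s)\in T$ whenever $u\in2^k$ and $s\in\omega^k$;
\item[(c)] if $(u,v,s)\in T$ and $(v,w,t)\in T$, then $(u,w,s+t)\in T$.
\end{enumerate}
\end{fact}

\subsection{Tagged spaces and simulations}

\begin{definition}
A \emph{tagged space} $X=(Z,*,(W_i)_{i\in\omega})$ consists of a zero-dimensional compact metrizable space $Z$, a point $*\in Z$, and closed sets $W_i\subseteq Z$, called \emph{tags}, with $W_0=Z$. We write $Z^X$ and $W_i^X$ when needed.

A \emph{morphism} $Y\to X$ is a continuous map $\sigma\colon Z^Y\to Z^X$ with $\sigma(*)=*$ and $\sigma(W_i^Y)\subseteq W_i^X$ for all $i$.
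\end{definition}

\begin{definition}
A \emph{simulation of $Y$ in $X$} is a relation ${\rhd}\subseteq Z^Y\times Z^X$ with the following properties.
\begin{enumerate}
\item[(S1)] There is $z$ with $*\rhd z$.
\item[(S2)] If $w\rhd z$ and $w\in W_i^Y$, then $z\in W_i^X$.
\item[(S3)] If $w\rhd z$ and $U$ is a clopen neighbourhood of $z$, then for every $w'$ close enough to $w$ there is $z'\in U$ with $w'\rhd z'$.
\end{enumerate}
\end{definition}

The graph of a morphism $Y\to X$ is a simulation of $Y$ in $X$.

\subsection{Coding analytic quasi-orders}

\begin{construction}\label{con:Xx}
Let $Z=\omega^{<\omega}\cup\omega^\omega$, with the empty sequence as base point. Sending a sequence to its set of finite initial segments identifies $Z$ with a closed subset of $2^{\omega^{<\omega}}$, and we give $Z$ this topology. It is generated by the sets $[s]=\{z: z\text{ extends }s\}$, for $s\in\omega^{<\omega}$, and their complements. The set $\omega^{<\omega}$ is dense, and $s^\frown m\to s$ as $m\to\infty$.

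Let $R$ and $T$ be as in Fact \ref{fact:LR}, and let $x\in2^\omega$. For $u\in2^k$, call $s\in\omega^k$ \emph{$(u,x)$-good} if all entries of $s$ are positive and $(u,x|k,s-1)\in T$. The tagged space $X_x$ has underlying space $Z$. Its tags are $Z$ itself and the finite sets
\[
V_{k,N}=\{0,\dots,N\}^k,\qquad
V^x_{u,N}=\{s\in V_{k,N}: s\text{ is not $(u,x)$-good}\},
\]
where $k,N\in\omega$ and $u\in2^k$. We enumerate the tags in a way which does not depend on $x$.
\end{construction}

Each tag depends on only finitely many digits of $x$.

\begin{proof}[Proof of Theorem \ref{main:coding}]
(1)$\Rightarrow$(2). Let $\alpha$ witness $x\rel y$. Define a length-preserving map $\sigma\colon Z\to Z$ by
\[ \sigma(z)(j)=\max\{z(j)-\alpha(j),0\}. \]
Every $t\in\omega^{<\omega}$ has finitely many preimages $s$, and $\sigma^{-1}([t])$ is the union of the corresponding sets $[s]$. So $\sigma$ is continuous. It fixes the base point and maps each $V_{k,N}$ into itself.

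Suppose that $s\in\omega^k$ and that $\sigma(s)$ is $(u,x)$-good. The entries of $\sigma(s)$ are positive, so $s=\sigma(s)+\alpha|k$. Both $(u,x|k,\sigma(s)-1)$ and $(x|k,y|k,\alpha|k)$ lie in $T$. By Fact \ref{fact:LR}(c), $s$ is $(u,y)$-good. Taking the contrapositive gives $\sigma(V^y_{u,N})\subseteq V^x_{u,N}$.

(2)$\Rightarrow$(3). Take the graph of the morphism.

(3)$\Rightarrow$(1). Let $\rhd$ be a simulation of $X_y$ in $X_x$. We construct $\beta,\gamma\in\omega^\omega$ such that all entries of $\gamma$ are positive and $\beta|k\rhd\gamma|k$ for every $k$. The case $k=0$ follows from (S1) and from (S2) for the tag $V_{0,0}=\{*\}$.

Suppose that $s\rhd t$, where $s,t\in\omega^k$. The set $U=[t]\setminus[t^\frown0]$ is a clopen neighbourhood of $t$. By (S3), for large $m$ there is $t'\in U$ with $s^\frown m\rhd t'$. By (S2) for a tag $V_{k+1,N}$ containing $s^\frown m$, the sequence $t'$ has length $k+1$. Hence $t'=t^\frown j$ with $j\geq1$. This completes the construction.

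Now fix $k$, put $u=x|k$, and choose $N$ with $\beta|k\in V_{k,N}$. By Fact \ref{fact:LR}(b), $\gamma|k$ is $(u,x)$-good, so $\gamma|k\notin V^x_{u,N}$. By (S2), $\beta|k\notin V^y_{u,N}$. Thus $\beta|k$ is $(u,y)$-good, which means that its entries are positive and $(x|k,y|k,\beta|k-1)\in T$. So $\beta-1$ witnesses $x\rel y$.
\end{proof}

\section{Application to $C^*$-algebras}

We write $\otimes$ for the minimal tensor product, $\odot$ for the algebraic one, and $\cK$ for the compact operators on $\ell^2$. We put $CA=C_0((0,1],A)$ and $SA=C_0((0,1),A)$. The mapping cone of a $*$-homomorphism $\psi\colon A\to B$ is
\[ \Cone(\psi)=\{(a,f)\in A\oplus CB: f(1)=\psi(a)\}. \]

\subsection{Borel parametrizations and bivariant $K$-theory}
Separable $C^*$-algebras are parametrized by sequences $\gamma\in\mathcal B(H)^\omega$, where $\gamma$ codes $C^*(\gamma)$. Suppose we are given algebras $A_t$ with generating sequences $a^t$, and that $t\mapsto\|P(a^t)\|$ is Borel for every $*$-polynomial $P$ over $\mathbb Q(i)$ without constant term. Then codes for the $A_t$ can be chosen as a Borel function of $t$ \cite[\S 2]{FTT14}. We call such a family \emph{Borel}. Minimal tensor products and mapping cones preserve Borel families, as one sees by writing down generators on a Hilbert space. Nuclearity is a Borel condition, and $K$-theory is Borel computable \cite{FTT13}.

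We use the following standard facts about separable algebras; see \cite{Bla98,CH,Cun,Hig,RS}.

\begin{fact}\label{fact:KK}
\leavevmode
\begin{enumerate}
\item Every homotopy invariant, stable, split exact functor to abelian groups factors through an additive functor on the $KK$-category. The ideal in a split extension with $KK$-contractible quotient is included by a $KK$-equivalence.
\item For $\alpha\in KK(A,B)$ there is an extension $0\to B\otimes\cK\xrightarrow{j}\cE\to A\to0$ with two splittings $\sigma_\pm$ such that $[j]\circ\alpha=[\sigma_+]-[\sigma_-]$. Here $B$ and $B\otimes\cK$ are identified in $KK$. Also, $\alpha$ is represented by a $*$-homomorphism $qA\to B\otimes\cK$, where $qA$ is a separable algebra with $qA\simKK A$.
\item $E$-theory has six-term sequences for all extensions, and it is universal among homotopy invariant, stable, half exact functors. If $A$ is nuclear, then $E(A,B)=KK(A,B)$.
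\item A $*$-homomorphism is a $KK$-equivalence if and only if its mapping cone is $KK$-contractible, that is, $KK$-equivalent to $0$. The same holds in $E$-theory.
\item An algebra satisfies the UCT if and only if it is $KK$-equivalent to a commutative algebra. If $K_*(A)=0$, then $A$ satisfies the UCT if and only if it is $KK$-contractible.
\end{enumerate}
\end{fact}

The next lemma lets us ignore units and simplicity until the end.

\begin{lemma}\label{lem:simple}
There is a Borel assignment $A\mapsto A^\sharp$ such that $A^\sharp$ is separable, unital, simple and purely infinite, and $A^\sharp\simKK A$.
\end{lemma}

\begin{proof}
Let $A=C^*(\gamma)\subseteq\mathcal B(H)$, and represent $\cO_2$ unitally on $\ell^2$. The unital algebra $A_1=A\otimes\cK+1\otimes\cO_2$ is a split extension of $\cO_2$ by $A\otimes\cK$. Hence $A_1\simKK A$. Represent $A_1$ with infinite multiplicity on $H_1=H\otimes\ell^2\otimes\ell^2$, and let $A^\sharp$ be the Toeplitz--Pimsner algebra of the bimodule $H_1\otimes A_1$. It is simple and purely infinite by Kumjian's theorem \cite{Kum}, and it is $KK$-equivalent to $A_1$ by Pimsner's theorem \cite{Pim}.

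The algebra $A^\sharp$ acts faithfully on $\bigoplus_{k\geq1}H_1^{\otimes k}$. There it is generated by $A_1$, acting on the first tensor factor, and by the creation operators of a fixed orthonormal basis. These generators are Borel functions of $\gamma$.
\end{proof}

\subsection{A sequence of representations of the free group}
Let $\F$ be the free group on generators $g_1,g_2$, let $\lambda$ be its regular representation, and put $Q=C^*_r(\F)$. For unitary representations $\pi,\rho$ of $\F$ and $\xi\in\C[\F\times\F]$, write
\[ \|\xi\|_{\pi,\rho}=\|(\pi\otimes\bar\rho)(\xi)\|, \]
where $\bar\rho$ is the conjugate representation. Let $\Sigma=\{g_1^{\pm1},g_2^{\pm1}\}$ and $h=\frac14\sum_{g\in\Sigma}(g,g)$. Fell's absorption principle and Kesten's formula give $\|h\|_{\lambda,\rho}=\|h\|_{\rho,\lambda}=\sqrt3/2$ for every $\rho$.

\begin{fact}[\cite{BC}; see also \cite{CM,Has}]\label{fact:random}
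Let $\pi_d\colon\F\to U(d)$ send $g_1,g_2$ to independent Haar unitaries. Almost surely, as $d\to\infty$:
\begin{itemize}
\item $\|\pi_d(c)\|\to\|\lambda(c)\|$ for all $c\in\C[\F]$;
\item the norm of $(\pi_d\otimes\bar\pi_d)(h)$ on the orthogonal complement of the invariant vector $\sum_je_j\otimes\bar e_j$ tends to $\sqrt3/2$.
\end{itemize}
\end{fact}

\begin{proposition}\label{prop:reps}
There are representations $\pi_n\colon\F\to U(d_n)$, for $n\in\omega$, with the following properties.
\begin{enumerate}
\item[(a)] $\|\pi_n(c)\|\to\|\lambda(c)\|$ for all $c\in\C[\F]$.
\item[(b)] The spectrum of $(\pi_m\otimes\bar\pi_n)(h)$ lies in $[-\frac9{10},\frac9{10}]\cup\{1\}$. It contains $1$ if and only if $m=n$.
\item[(c)] For every $\xi\in\C[\F\times\F]$ the limit $\|\xi\|_\Delta=\lim_n\|\xi\|_{\pi_n,\pi_n}$ exists, and
\[ \lim_{M\to\infty}\ \sup_{m,n\geq M}\|\xi\|_{\pi_m,\pi_n}=\|\xi\|_\Delta. \]
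\end{enumerate}
\end{proposition}

\begin{proof}
Take a sequence as in Fact \ref{fact:random}. We pass to subsequences several times, keeping the notation $\pi_n$. Property (a) holds, and (b) holds for $m=n$ once finitely many terms are dropped.

By (a), every subsequence of $(\pi_n)$ or of $(\bar\pi_n)$ embeds $Q$ into the corresponding quotient $\prod M_{d_n}/\bigoplus M_{d_n}$. Tensoring with an exact algebra preserves both this embedding and the quotient. Matrix algebras and $Q$ are exact \cite{BO}. So if $\rho$ is finite-dimensional or $\rho=\lambda$, then
\begin{equation}\label{eq:exact}
\lim_n\|\xi\|_{\rho,\pi_n}=\|\xi\|_{\rho,\lambda}
\quad\text{and}\quad
\lim_n\|\xi\|_{\pi_n,\rho}=\|\xi\|_{\lambda,\rho}.
\end{equation}
Enumerate $\mathbb Q(i)[\F\times\F]$ as $\xi_0=h,\xi_1,\dots$. By \eqref{eq:exact} we can choose a subsequence such that, whenever $j\leq m<n$, both
\[
\big|\,\|\xi_j\|_{\pi_m,\pi_n}-\|\xi_j\|_{\pi_m,\lambda}\big|
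\quad\text{and}\quad
\big|\,\|\xi_j\|_{\pi_n,\pi_m}-\|\xi_j\|_{\lambda,\pi_m}\big|
\]
are less than $2^{-m}/100$. Taking $j=0$ gives (b) for $m\neq n$. Using \eqref{eq:exact} with $\rho=\lambda$, we also obtain
\begin{equation}\label{eq:offdiag}
\|\xi\|_{\pi_m,\pi_n}\to\|\xi\|_{\lambda,\lambda}\qquad\text{as }m,n\to\infty\text{ with }m\neq n.
\end{equation}
A diagonal argument gives a further subsequence along which $\|\xi\|_\Delta$ exists. Both statements pass from the $\xi_j$ to all $\xi$, since all these seminorms are dominated by the $\ell^1$-norm.

Let $\cD$ be the $C^*$-completion of $\C[\F\times\F]$ for $\|\cdot\|_\Delta$. By (a), it is generated by two commuting unital copies of $Q$. As $Q$ is unital and simple \cite{Pow}, it is a central simple algebra. So $Q\odot Q$ is a simple algebra, and it embeds in $\cD$. By Takesaki's theorem on the minimal norm, $\|\xi\|_{\lambda,\lambda}\leq\|\xi\|_\Delta$. Together with \eqref{eq:offdiag}, this proves (c).
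\end{proof}

We fix these representations and the algebra $\cD$, and we identify $Q$ with the first of its two copies in $\cD$. We also fix a continuous function $\chi$ on $[-1,1]$ which vanishes on $[-1,\frac9{10}]$ and has $\chi(1)=1$.

\begin{lemma}\label{lem:pDelta}
The element $p_\Delta=\chi(h)\in\cD$ is a projection, and its class in $K_0(\cD)$ is nonzero.
\end{lemma}

\begin{proof}
By definition, $\cD$ embeds in $\prod M_{d_n^2}/\bigoplus M_{d_n^2}$. By (b), $p_\Delta$ is represented there by a sequence of nonzero projections. Taking ranks defines a homomorphism $K_0(\cD)\to\prod\mathbb Z/\bigoplus\mathbb Z$, and it does not kill $[p_\Delta]$.
\end{proof}

\subsection{The algebra of a tagged space}
Fix a partition of $\omega$ into infinite sets $L_i$, for $i\in\omega$. Write $i(n)=i$ when $n\in L_i$. We think of the representations $\pi_n$ with $n\in L_i$ as labels for the $i$-th tag.

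\begin{construction}\label{con:A}
Let $X=(Z,*,(W_i))$ be a tagged space. Let
\[ B_X\subseteq\prod_nC(W_{i(n)},M_{d_n}) \]
be the $C^*$-algebra generated by:
\begin{itemize}
\item the ideal $\bigoplus_nC(W_{i(n)},M_{d_n})$;
\item the central elements $f=(f|_{W_{i(n)}})_n$, for $f\in C(Z)$;
\item the unitaries $u_g=(\pi_n(g))_n$, for $g\in\F$.
\end{itemize}
For $b\in B_X$ and $w\in W_{i(n)}$, write $b(n,w)\in M_{d_n}$ for the value of the $n$-th coordinate at $w$. The same notation is used for matrices over $B_X$.

By Proposition \ref{prop:reps}(a), sending $b$ to the class of $(b(n,*))_{n\in L_0}$ defines a surjective $*$-homomorphism $q_X\colon B_X\to Q$. It kills the direct sum, and $q_X(fu_g)=f(*)\lambda(g)$. Put $I_X=\ker q_X$. Note that $I_X+\operatorname{span}\{u_g\}$ is dense in $B_X$. Define
\[ A_X=\{f\in CB_X: f(1)\in I_X\}. \]
For two tagged spaces $X$ and $Y$, define
\[ P_{X,Y}=\{(f,f')\in CB_X\oplus CB_Y: q_X(f(1))=q_Y(f'(1))\}. \]
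Let $\iota_X\colon A_X\to P_{X,Y}$ and $\iota_Y\colon A_Y\to P_{X,Y}$ be the coordinate inclusions.
\end{construction}

All of these algebras are separable, and there are exact sequences
\begin{gather}
0\to CI_X\to A_X\to SQ\to0,\label{eq:A}\\
0\to A_Y\xrightarrow{\ \iota_Y\ }P_{X,Y}\to CB_X\to0.\label{eq:P}
\end{gather}
Cones are contractible. So every $A_X$ is $E$-equivalent to $SQ$, and $\iota_Y$ is always an $E$-equivalence.

\begin{lemma}\label{lem:positive}
If there is a morphism $Y\to X$, then $\iota_Y$ is a $KK$-equivalence.
\end{lemma}

\begin{proof}
Let $\sigma$ be a morphism. The formula $(\sigma^*b)(n,w)=b(n,\sigma(w))$ defines a $*$-homomorphism $\sigma^*\colon B_X\to B_Y$ with $q_Y\circ\sigma^*=q_X$. Hence $f\mapsto(f,\sigma^*\circ f)$ splits \eqref{eq:P}, and Fact \ref{fact:KK}(1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:sandwich}(1)]
By Lemma \ref{lem:positive} and symmetry, $A_X\simKK P_{X,Y}\simKK A_Y$.
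\end{proof}

\subsection{The invariant detecting simulations}

\begin{definition}
Let $B$ be a $C^*$-algebra. For $b\in B$ and $g\in\F$, let $b\otimes g$ denote the class of $(b\otimes\bar\pi_n(g))_n$ in
\[ \prod_n(B\otimes M_{d_n})\Big/\bigoplus_n(B\otimes M_{d_n}). \]
Let $B^\nat$ be the closed linear span of these elements. It is a $C^*$-algebra.
\end{definition}

A completely positive map $\Phi\colon B\to B'$ induces a bounded positive map $\Phi^\nat\colon B^\nat\to B'^\nat$, by applying $\Phi\otimes\id$ in each coordinate. If $\Phi$ is a $*$-homomorphism, then so is $\Phi^\nat$. The functor $\nat$ takes subalgebras to subalgebras and ideals to ideals. If $(b_\nu)$ is an approximate unit for $B$, then $(b_\nu\otimes1)$ is one for $B^\nat$.

\begin{lemma}\label{lem:functor}
There are natural identifications $(B\otimes\cK)^\nat=B^\nat\otimes\cK$ and, for every interval $\Omega$, $C_0(\Omega,B)^\nat=C_0(\Omega,B^\nat)$. The functor $B\mapsto K_1(B^\nat)$ on separable algebras factors through the $KK$-category.
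\end{lemma}

\begin{proof}
The first identification is clear with $M_k$ in place of $\cK$, and it follows for $\cK$ by density. For the second, consider a finite sum $\sum_j(f_j\otimes b_j)\otimes s_j$ with $f_j\in C_0(\Omega)$, $b_j\in B$ and $s_j\in\F$. Its norms in the two algebras are $\limsup_n\sup_tF_n(t)$ and $\sup_t\limsup_nF_n(t)$, where
\[ F_n(t)=\Big\|\sum_jf_j(t)\,b_j\otimes\bar\pi_n(s_j)\Big\|. \]
The two agree, because the $F_n$ are equicontinuous on the one-point compactification of $\Omega$. Hence $K_1((\cdot)^\nat)$ is stable and homotopy invariant.

Let $r\colon\cE\to B$ be a surjection with kernel $J$ and splitting $\sigma$. Then $\xi-\sigma^\nat r^\nat(\xi)\in J^\nat$ for $\xi=a\otimes g$, and so for all $\xi\in\cE^\nat$. Thus $\ker r^\nat=J^\nat$, and the functor is split exact. Now apply Fact \ref{fact:KK}(1).
\end{proof}

We next describe $B_X^\nat$ near each point of $Z$.

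\begin{lemma}\label{lem:fibres}
Let $X$ be a tagged space. There are $*$-homomorphisms $e_w\colon B_X^\nat\to\cD$, for $w\in Z$, such that $e_w(fu_g\otimes g')=f(w)(g,g')$ and the following hold.
\begin{enumerate}
\item For each $\xi\in B_X^\nat$, the map $w\mapsto e_w(\xi)$ is continuous.
\item If $\xi$ is represented by $(\xi_n)_n$ and $w\in W_i$, then
\[ \|e_w(\xi)\|=\lim_{n\in L_i}\|\xi_n(n,w)\|. \]
\item We have $e_*(b\otimes g)=q_X(b)\,(1,g)$ for $b\in B_X$, and $\ker e_*=I_X^\nat$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the finite sums
\[ \xi=\sum_jf_ju_{s_j}\otimes t_j+\sum_kc_k\otimes t_k', \]
where $s_j,t_j,t_k'\in\F$ and the $c_k$ lie in the direct sum ideal. They form a dense $*$-subalgebra of $B_X^\nat$. Put $e_w(\xi)=\sum_jf_j(w)(s_j,t_j)$. If $w\in W_i$, then along $n\in L_i$ the matrix $\xi_n(n,w)$ differs from the image of this sum under $\pi_n\otimes\bar\pi_n$ by a term tending to $0$. So (2) holds for such $\xi$, by Proposition \ref{prop:reps}(c). Taking $i=0$ shows that $e_w$ is well defined and contractive for every $w$. It is clearly a $*$-homomorphism. Statements (1), (2) and the formula in (3) now extend by continuity, and the formula gives $I_X^\nat\subseteq\ker e_*$.

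For the reverse inclusion, given $\zeta=\sum c_{g,g'}(g,g')\in\C[\F\times\F]$ put $\tilde\zeta=\sum c_{g,g'}u_g\otimes g'$. These elements have dense image in $B_X^\nat/I_X^\nat$. Let $z_M\in B_X$ be the projection onto the coordinates $m\geq M$. Since $1-z_M\in I_X$,
\[
\|\tilde\zeta+I_X^\nat\|\leq\|(z_M\otimes1)\tilde\zeta\|\leq\sup_{m,n\geq M}\|\zeta\|_{\pi_m,\pi_n}.
\]
By Proposition \ref{prop:reps}(c), the right side tends to $\|\zeta\|_\Delta=\|e_*(\tilde\zeta)\|$. So $e_*$ induces an isometry on $B_X^\nat/I_X^\nat$.
\end{proof}

Define
\[ p=\chi\Big(\frac14\sum_{g\in\Sigma}u_g\otimes g\Big)\in B_X^\nat. \]
This element is represented by the sequence of $p_n\in B_X\otimes M_{d_n}$ given by $p_n(m,w)=\chi\big((\pi_m\otimes\bar\pi_n)(h)\big)$. By Proposition \ref{prop:reps}(b), each $p_n$ is a projection, and
\begin{equation}\label{eq:support}
p_n(m,w)=0\quad\text{whenever }m\neq n.
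\end{equation}
So $p$ is a projection, and $e_w(p)=p_\Delta$ for all $w$. The next proposition is where the labels are used.

\begin{proposition}\label{prop:cp}
Let $\Phi\colon B_X\to B_Y$ be completely positive, and suppose that $\Phi^\nat(p)\notin I_Y^\nat$. Then there is a simulation of $Y$ in $X$.
\end{proposition}

\begin{proof}
For a clopen set $U\subseteq Z^X$, put $a_U=\Phi^\nat((1_U\otimes1)p)\in B_Y^\nat$. These elements are positive, and $U\mapsto a_U$ is finitely additive. For $w\in Z^Y$ and $z\in Z^X$ define
\[ w\rhd z\iff e_w(a_U)\neq0\text{ for every clopen }U\ni z. \]
We first observe that
\begin{equation}\label{eq:somez}
e_w(a_U)\neq0\implies w\rhd z\text{ for some }z\in U.
\end{equation}
Otherwise, by compactness, $U$ is covered by finitely many clopen sets $U_j$ with $e_w(a_{U_j})=0$. Then $0\leq a_U\leq\sum_ja_{U_j}$ forces $e_w(a_U)=0$.

By Lemma \ref{lem:fibres}(3), $e_*(a_{Z^X})\neq0$. So \eqref{eq:somez} gives (S1). If $w\rhd z$ and $U\ni z$ is clopen, then $e_{w'}(a_U)\neq0$ for all $w'$ near $w$, by Lemma \ref{lem:fibres}(1). So \eqref{eq:somez} gives (S3).

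For (S2), suppose that $w\in W_i^Y$ and $z\notin W_i^X$. Choose a clopen set $U\ni z$ disjoint from $W_i^X$. For $n\in L_i$, the $n$-th coordinate of $1_U\in B_X$ is zero, so $(1_U\otimes1)p_n=0$ by \eqref{eq:support}. Hence $a_U$ is represented by a sequence which vanishes on $L_i$. By Lemma \ref{lem:fibres}(2), $e_w(a_U)=0$. So $w\rhd z$ fails.
\end{proof}

We now turn $p$ into a $K$-theory class. Let $\varphi(t)=e^{2\pi it}-1$. Since $SB_X\subseteq A_X$, Lemma \ref{lem:functor} lets us regard $\varphi\otimes p$ as an element of $A_X^\nat$. Then $v=1+\varphi\otimes p$ is a unitary in the unitization. Put
\[ \kappa_X=[v]\in K_1(A_X^\nat). \]

\begin{lemma}\label{lem:nonzero}
For all $X$ and $Y$, the class $(\iota_X)_*\kappa_X\in K_1(P_{X,Y}^\nat)$ is nonzero. In particular, $\kappa_X\neq0$.
\end{lemma}

\begin{proof}
We have $P_{X,Y}^\nat\subseteq C(B_X^\nat)\oplus C(B_Y^\nat)$, the direct sum of the two cones. Apply $e_*$ pointwise in each summand. By the formula in Lemma \ref{lem:fibres}(3), the two resulting paths in $\cD$ agree at $t=1$. Gluing them there gives a $*$-homomorphism $P_{X,Y}^\nat\to C_0((0,2),\cD)$. It sends $\iota_X^\nat(v)$ to the loop which equals $1+\varphi(t)p_\Delta$ on $(0,1]$ and $1$ on $[1,2)$. The class of this loop is the image of $[p_\Delta]$ under the Bott isomorphism. It is nonzero by Lemma \ref{lem:pDelta}.
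\end{proof}

\begin{proposition}\label{prop:kill}
If there is no simulation of $Y$ in $X$, then $\alpha_*\kappa_X=0$ for every $\alpha\in KK(A_X,A_Y)$.
\end{proposition}

\begin{proof}
Put $N=A_Y\otimes\cK$ and $J=CI_Y\otimes\cK$. Choose an extension $0\to N\xrightarrow{j}\cE\to A_X\to0$ with splittings $\sigma_\pm$ representing $\alpha$, as in Fact \ref{fact:KK}(2). Then $J$ is an ideal of $\cE$, so $J^\nat$ is an ideal of $\cE^\nat$. By Lemma \ref{lem:functor},
\[ J^\nat=C_0((0,1],I_Y^\nat\otimes\cK)\subseteq N^\nat\subseteq C_0((0,1],B_Y^\nat\otimes\cK). \]

Fix $\sigma\in\{\sigma_+,\sigma_-\}$ and $b\in N$. Define a completely positive map $\Psi\colon B_X\to N$ by
\[ \Psi(a)=b^*\sigma(|\varphi|^2\otimes a)\,b. \]
Evaluating $\Psi(a)$ at some $t\in(0,1]$ and taking a diagonal matrix entry gives a completely positive map $B_X\to B_Y$. By Proposition \ref{prop:cp}, every diagonal entry of $\Psi^\nat(p)(t)$ therefore lies in $I_Y^\nat$. As $\Psi^\nat(p)$ is positive, it follows that $\Psi^\nat(p)\in J^\nat$. But $\Psi^\nat(p)=c^*c$ for $c=\sigma^\nat(\varphi\otimes p)(b\otimes1)$. Hence
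\begin{equation}\label{eq:inJ}
\sigma_\pm^\nat(\varphi\otimes p)(b\otimes1)\in J^\nat\qquad\text{for all }b\in N.
\end{equation}

The map $\sigma_+-\sigma_-$ takes values in $N$. So the element $\delta=\sigma_+^\nat(v)-\sigma_-^\nat(v)$ lies in $N^\nat$. Letting $b$ run through an approximate unit of $N$ in \eqref{eq:inJ} shows that $\delta\in J^\nat$. Therefore
\[ \sigma_+^\nat(v)\,\sigma_-^\nat(v)^*=1+\delta\,\sigma_-^\nat(v)^* \]
is a unitary in the unitization of the contractible algebra $J^\nat$, and its $K_1$-class is zero. Thus
\[ j_*\alpha_*\kappa_X=(\sigma_+)_*\kappa_X-(\sigma_-)_*\kappa_X=0. \]
Finally, $j_*$ is injective by split exactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:sandwich}(2)]
A $KK$-equivalence $\alpha\in KK(A_X,A_Y)$ induces an isomorphism $K_1(A_X^\nat)\to K_1(A_Y^\nat)$. So $\alpha_*\kappa_X\neq0$ by Lemma \ref{lem:nonzero}, and Proposition \ref{prop:kill} gives a simulation.
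\end{proof}

\begin{corollary}\label{cor:iota}
If $\iota_Y\colon A_Y\to P_{X,Y}$ is a $KK$-equivalence, then there is a simulation of $Y$ in $X$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:nonzero}, the class $[\iota_Y]^{-1}\circ[\iota_X]$ does not kill $\kappa_X$.
\end{proof}

\subsection{Completeness of $KK$-equivalence and of the UCT}
Fix an analytic equivalence relation $R$ on $2^\omega$, and let $X_x$ be the tagged spaces of Construction \ref{con:Xx}. We abbreviate $B_{X_x}$, $A_{X_x}$ and $P_{X_x,X_y}$ to $B_x$, $A_x$ and $P_{x,y}$. Let $N_{x,y}$ be the mapping cone of the inclusion $A_y\to P_{x,y}$.

\begin{lemma}\label{lem:Borel}
The families $x\mapsto A_x$ and $(x,y)\mapsto N_{x,y}$ are Borel.
\end{lemma}

\begin{proof}
Let $X_\top$ be the tagged space with the same underlying pointed space $Z$ and with all tags equal to $Z$. Restriction gives a surjection $B_\top\to B_x$ which commutes with the maps to $Q$. It induces surjections $A_\top\to A_x$ and $P_{\top,\top}\to P_{x,y}$, and hence a surjection $N_{\top,\top}\to N_{x,y}$.

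The image of $b\in B_\top$ in $B_x$ has norm
\[ \sup\{\|b(n,s)\|: n\in\omega,\ s\in\omega^{<\omega}\cap W_{i(n)}^{X_x}\}. \]
This is a Borel function of $x$, since each tag depends on finitely many digits of $x$. The norm of the image of a fixed element of $A_\top$ or $N_{\top,\top}$ is a supremum of countably many such functions of $x$ or of $y$. So the images of fixed dense sequences in $A_\top$ and $N_{\top,\top}$ are generating sequences as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:KK}]
The relation $\simKK$ is analytic by Theorem \ref{thm:PST}. If $x\rel y$, then also $y\rel x$, so Theorem \ref{main:coding} gives morphisms between $X_x$ and $X_y$ in both directions. Then $A_x\simKK A_y$ by Theorem \ref{main:sandwich}(1). Conversely, if $A_x\simKK A_y$, then Theorem \ref{main:sandwich}(2) gives a simulation of $X_y$ in $X_x$. So $x\rel y$ by Theorem \ref{main:coding}.

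Put $D_x=A_x^\sharp$. This is a Borel assignment by Lemmas \ref{lem:simple} and \ref{lem:Borel}. By \eqref{eq:A}, every $D_x$ is $E$-equivalent to $SQ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:UCT}]
The set in question is analytic by Theorem \ref{thm:PST}. By \eqref{eq:P}, every $N_{x,y}$ is $E$-contractible, so it has trivial $K$-theory. Hence it satisfies the UCT if and only if it is $KK$-contractible, that is, if and only if $A_y\to P_{x,y}$ is a $KK$-equivalence. Lemma \ref{lem:positive}, Corollary \ref{cor:iota} and Theorem \ref{main:coding} now give
\begin{equation}\label{eq:UCT}
x\rel y\iff N_{x,y}\simKK0\iff N_{x,y}\text{ satisfies the UCT}.
\end{equation}
Let $\mathcal A\subseteq2^\omega$ be a nonempty analytic set, and fix $y_0\in\mathcal A$. Define $x\rel y$ to mean that $x=y$ or $x,y\in\mathcal A$. Then $x\in\mathcal A$ if and only if $N_{x,y_0}^\sharp$ satisfies the UCT.
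\end{proof}

One consequence is that $E$-theory and the $K$-theory of all tensor products together cannot detect the UCT.

\begin{corollary}
There is a separable $E$-contractible $C^*$-algebra $N$ which fails the UCT, although $K_*(N\otimes_{\min}D)=K_*(N\otimes_{\max}D)=0$ for every separable $C^*$-algebra $D$.
\end{corollary}

\begin{proof}
Choose $R$ to be non-Borel. Consider the set of pairs $(x,y)$ such that $K_*(N_{x,y}\otimes D)=0$ for all separable $D$. It is coanalytic, and it contains $R$ by \eqref{eq:UCT}. By Suslin's theorem it contains a pair $(x,y)\notin R$. Take $N=N_{x,y}$. The functor $K_*(\,\cdot\otimes_{\max}D)$ is half exact, so it vanishes on $E$-contractible algebras.
\end{proof}

\subsection{The nuclear case}
We attach to every separable $C^*$-algebra a countable structure which records the components of the spaces of approximate solutions to polynomial relations.

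\begin{construction}
A \emph{condition} $c$ consists of variables $x_1,\dots,x_k$ and a finite set of pairs $(P,r)$. Here $P$ is a $*$-polynomial over $\mathbb Q(i)$ in these variables, without constant term, and $r>0$ is rational. We require each variable to occur as some $P$. For a $C^*$-algebra $A$, put
\[ c(A)=\{a\in A^k:\|P(a)\|<r\text{ for all }(P,r)\in c\}. \]
Let $\cM_c(A)$ be the set of path components of this open set. It is countable when $A$ is separable.

Let $U_c$ be the universal $C^*$-algebra with generators $x=(x_1,\dots,x_k)$ and relations $\|P(x)\|\leq r$ for $(P,r)\in c$. A point of $c(A)$ defines a $*$-homomorphism $U_c\to A$, and a path in $c(A)$ defines a homotopy.

A \emph{substitution} from $d$ to $c$ is a tuple $f$ of $*$-polynomials as above, in the variables of $d$, such that $f(x)\in c(U_d)$. It defines a $*$-homomorphism $f^*\colon U_c\to U_d$. It also maps $d(A)$ into $c(A)$, and so induces a map $\zeta\mapsto f\cdot\zeta$ from $\cM_d(A)$ to $\cM_c(A)$. Substitutions are closed under composition.

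Let $\cM(A)$ be the structure with a sort $\cM_c(A)$ for every condition and a function for every substitution. Its language is countable and does not depend on $A$.
\end{construction}

\begin{lemma}\label{lem:M}
The functor $\cM$ is homotopy invariant and preserves sequential inductive limits. The map $A\mapsto\cM(A)$ is Borel.
\end{lemma}

\begin{proof}
Homotopy invariance is clear, since $*$-homomorphisms are contractive. Let $A=\varinjlim A_n$. Every component of $c(A)$ is open, so it contains the image of a tuple from some $A_n$. After increasing $n$, this tuple lies in $c(A_n)$. If two such tuples have images in the same component, then the images are joined in $c(A)$ by a polygonal path with vertices coming from some $A_n$. Along the lifted path, the norms $\|P(\cdot)\|$ computed at later stages decrease to the norms in $A$. By compactness, the path lies in $c(A_{n'})$ for large $n'$. Thus $\cM(A)=\varinjlim\cM(A_n)$.

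A code for $A$ enumerates a dense $\mathbb Q(i)$-$*$-subalgebra $A_0$. Every component of $c(A)$ meets $A_0^k$. Two points of $A_0^k$ lie in the same component exactly when they are joined in $c(A)$ by a polygonal path with vertices in $A_0^k$. This is a Borel condition, because the maximum of $\|P(\cdot)\|$ on a segment is its supremum over the rational points. Substitutions preserve $A_0$. Choosing the first tuple in each component gives a Borel code for $\cM(A)$.
\end{proof}

An \emph{intertwining} of $A$ and $B$ consists of inductive systems of separable algebras with $A=\varinjlim A_n$ and $B=\varinjlim B_n$, and of $*$-homomorphisms $A_n\to B_n\to A_{n+1}$ whose consecutive composites are homotopic to the connecting maps. It induces isomorphisms $K_0(A)\cong K_0(B)$ and, by Lemma \ref{lem:M}, $\cM(A)\cong\cM(B)$.

\begin{fact}\label{fact:shape}
\leavevmode
\begin{enumerate}
\item If $A$ and $B$ are $E$-equivalent, then $SA\otimes\cK$ and $SB\otimes\cK$ admit an intertwining.
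\item Given an intertwining of $A$ and $B$, there is an $E$-equivalence from $A$ to $B$ which induces the same isomorphism on $K_0$.
\end{enumerate}
\end{fact}

Part (1) follows from Dadarlat's theorem that algebras which are isomorphic in the asymptotic category are shape equivalent \cite{Dad}. For (2), inductive limits are colimits in Hausdorffized $E$-theory \cite[Theorem B]{CS}. So an intertwining gives an isomorphism in that category which is compatible with the maps from the stages. Every lift of such an isomorphism to $E$-theory is invertible \cite{BD,CS}.

\begin{proposition}\label{prop:M}
Let $A$ and $B$ be separable. Every isomorphism $\theta\colon\cM(A)\to\cM(B)$ is induced by an intertwining.
\end{proposition}

\begin{proof}
Let $a=(a_j)$ be a dense sequence in $A$. Choose increasing conditions $c_n$ whose union is the set of all $(P,r)$ with $\|P(a)\|<r$. Arrange that for every $(P,r)\in c_n$ there is $(P,r')\in c_{n+1}$ with $r'<r$. Then forgetting variables is a substitution from $c_{n+1}$ to $c_n$, and $A=\varinjlim U_{c_n}$. Let $a^n\in\cM_{c_n}(A)$ be the component of the relevant initial segment of $a$. We make two observations.
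\begin{enumerate}
\item[(i)] Every $\zeta\in\cM_c(A)$ has the form $f\cdot a^n$, for any large $n$ and some substitution $f$ from $c_n$ to $c$. Indeed, $\zeta$ contains a tuple of terms $a_j$, and the corresponding tuple of variables lies in $c(U_{c_n})$ for large $n$.
\item[(ii)] If $f\cdot a^n=f'\cdot a^n$, then $f^*$ and $f'^*$ become homotopic after composing with a connecting map $U_{c_n}\to U_{c_{n'}}$. Indeed, by Lemma \ref{lem:M} the tuples $f(x)$ and $f'(x)$ are joined by a path in $c(U_{c_{n'}})$ for large $n'$.
\end{enumerate}
Choose $d_m$ and $b^m$ for $B$ in the same way.

Fix $n_1$. By (i), we can write $\theta(a^{n_1})=f_1\cdot b^{m_1}$ and $\theta^{-1}(b^{m_1})=f_1'\cdot a^{n_2}$ with $n_2>n_1$. As $\theta$ commutes with substitutions, $(f_1\circ f_1')\cdot a^{n_2}=a^{n_1}$. By (ii), after increasing $n_2$, the composite
\[ U_{c_{n_1}}\xrightarrow{f_1^*}U_{d_{m_1}}\xrightarrow{f_1'^*}U_{c_{n_2}} \]
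is homotopic to the connecting map. Next write $\theta(a^{n_2})=f_2\cdot b^{m_2}$, and increase $m_2$ in the same way. Continuing back and forth produces an intertwining. The isomorphism it induces sends each $a^{n_j}$ to $\theta(a^{n_j})$, so it equals $\theta$ by (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:nuclear}]
\emph{Upper bounds.} By Fact \ref{fact:shape}, Proposition \ref{prop:M} and Bott periodicity,
\begin{equation}\label{eq:E}
A\text{ and }B\text{ are $E$-equivalent}\iff\cM(SA\otimes\cK)\cong\cM(SB\otimes\cK).
\end{equation}
So $E$-equivalence reduces to graph isomorphism, by Lemma \ref{lem:M}. On nuclear algebras it coincides with $KK$-equivalence.

Let $c$ be the condition given by $\|x\|<2$, $\|x-x^*\|<\frac1{100}$ and $\|x^2-x\|<\frac1{100}$. Functional calculus gives a natural map $\cM_c(A)\to K_0(A)$. For unital $A$, expand $\cM(A)$ by a constant naming the component of $1_A$. The expanded structure is still a Borel function of $A$. An isomorphism of expanded structures is induced by an intertwining, which then sends $[1_A]$ to $[1_B]$. By Fact \ref{fact:shape}(2) and Theorem \ref{thm:KP}, the expanded structure is a complete invariant for unital Kirchberg algebras.

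\emph{Lower bounds.} By \cite{GL}, there is a Borel map sending a countable abelian group $G$ to a unital Kirchberg algebra which satisfies the UCT and has $(K_0,[1],K_1)\cong(G,0,0)$. This map reduces isomorphism of groups to each of the three relations. Graph isomorphism reduces to isomorphism of countable abelian groups by \cite{PS}.

\emph{The UCT.} Let $\mathfrak B$ be the set of separable algebras which are $E$-equivalent to a commutative algebra. It is analytic by \eqref{eq:E}. A nuclear algebra satisfies the UCT if and only if it lies in $\mathfrak B$, so it suffices to show that $\mathfrak B$ is Borel. We claim that $A\notin\mathfrak B$ if and only if
\begin{itemize}
\item[($\dagger$)] there are $B\in\mathfrak B$ and a $*$-homomorphism $\psi\colon B\to A\otimes\cK$ such that $\Cone(\psi)$ has trivial $K$-theory but is not $E$-contractible.
\end{itemize}
Suppose that $A\in\mathfrak B$. By the UCT for commutative algebras, a $*$-homomorphism between members of $\mathfrak B$ which is bijective on $K$-theory is an $E$-equivalence. So ($\dagger$) fails.

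Suppose that $A\notin\mathfrak B$. By \cite{RS}, there are a separable commutative algebra $B_0$ and a class in $KK(B_0,A)$ which is bijective on $K$-theory. Represent this class by $\psi\colon qB_0\to A\otimes\cK$. Then $qB_0\in\mathfrak B$, and $\psi$ is not an $E$-equivalence. So ($\dagger$) holds.

By \eqref{eq:E}, an algebra $N$ is $E$-contractible if and only if every sort of $\cM(SN\otimes\cK)$ is a singleton. This is a Borel condition, and so is $K_*(N)=0$. Codes for $*$-homomorphisms form a standard Borel space \cite[\S 2.5]{PST}. Hence ($\dagger$) is an analytic condition on $A$, and $\mathfrak B$ is Borel by Suslin's theorem.
\end{proof}

\subsection{Questions}
The algebras $B_X$ are built from a non-exact extension of $C^*_r(\F)$. The examples of \cite{Ska88} show that the UCT also fails among exact algebras. Our results leave this intermediate class open.

\begin{question}
Is $KK$-equivalence of separable exact $C^*$-algebras a complete analytic equivalence relation? Is the UCT a Borel condition on exact algebras?
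\end{question}

In the equivariant setting, excision can fail even when the underlying algebras are nuclear.

\begin{question}
Is there a countable group $G$ for which $KK^G$-equivalence of separable nuclear $G$-$C^*$-algebras is a complete analytic equivalence relation?
\end{question}

\end{document}
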